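\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Topology of area-minimizing hypersurfaces]{Area-minimizing hypersurfaces of infinitely many topological types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every ambient dimension at least nine the homological Plateau problem for hypersurfaces mod $2$ can have smooth solutions of infinitely many topological types. The manifold, the metric and the homology class are fixed, and the dimension is optimal. The solutions are smoothings of a circle of Simons cones. We make all of them minimize simultaneously by inserting them into a family of one-sided hypersurfaces that cross each other.
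\end{abstract}

\maketitle

\section{Introduction}

Let $(N^{n+1},g)$ be a closed Riemannian manifold. Every class in $H_n(N;\Z_2)$ contains a hypersurface of least area, which is smooth outside a set of dimension at most $n-7$, see \cite{Federer}. There can be infinitely many such minimizers, as the hyperplanes in real projective space show. A basic issue is how much they can differ from each other.

\begin{question}[Finiteness]\label{q1}
Do the smooth area-minimizing hypersurfaces in a given homology class fall into finitely many diffeomorphism types?
\end{question}

\begin{question}[Betti number control]\label{q2}
Are the Betti numbers of a smooth closed embedded stable minimal hypersurface in $(N,g)$ bounded in terms of its area?
\end{question}

For $n+1\le 7$ both answers are positive by the compactness theorem of Schoen--Simon \cite{SS}. Chodosh--Ketover--Maximo \cite{CKM} and Buzano--Sharp \cite{BuSh} extended the finiteness to hypersurfaces of bounded Morse index. In the same dimensions, Song \cite{Song} proved that
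\begin{equation}\label{song}
\sum_i b_i(M)\le C(N,g,A)\,\big(1+\operatorname{index}(M)\big)
\end{equation}
for closed embedded minimal hypersurfaces of area at most $A$. For $n+1=8$ smooth minimizers can converge to singular ones. Nevertheless, Edelen \cite{Edelen} showed, by means of the {\L}ojasiewicz--Simon inequality, that bounds for area and index still leave only finitely many diffeomorphism types.

For $n+1\ge9$ singularities need not be isolated. Simon \cite{Simon_sing} constructed smooth metrics with stable hypersurfaces whose singular set is an arbitrary closed subset of $\R^{n-7}$, and Liu \cite{Liu} showed that such examples are area-minimizing. These works concern the singular set of one hypersurface. Regarding topology, Song conjectured that \eqref{song} has counterexamples in high dimensions. Maximo--Reiser--Semola \cite{MRS} found index one hypersurfaces with unbounded first Betti number, but in a sequence of different ambient manifolds.

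We show that finiteness fails even for absolute minimizers.

\begin{theorem}[Infinitely many topological types]\label{thm_main}
There is a smooth Riemannian metric on $\Sph^8\times \Sph^1$ for which the nonzero class in $H_8(\Sph^8\times\Sph^1;\Z_2)$ contains smooth closed connected embedded hypersurfaces $M_1,M_2,\ldots$, each of least area in this class, with Euler characteristic
\[
\chi(M_j)=2j-2 .
\]
\end{theorem}

Taking products with tori and comparing with \cite{SS,Edelen}, we obtain:

\begin{corollary}[Sharp dimension]\label{cor_main}
The answer to Question \ref{q1}, and likewise to Question \ref{q2}, is positive for all $(N^{n+1},g)$ if and only if $n+1\le 8$. In particular, for $n+1\ge 9$ the estimate \eqref{song} fails already for index zero.
\end{corollary}

The hypersurfaces $M_j$ are one-sided, and the proof depends on this. We make no claim about integral homology classes or real analytic metrics.

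The construction goes as follows. The Simons cone can be smoothed towards either of its two sides \cite{BDG}. Along a circle of Simons cones we solve a Plateau problem whose solution changes sides $2j$ times, and we show that it is smooth (Proposition \ref{prop_tube}). This produces the topology. Each $j$ requires a different perturbation of the metric, however, and all perturbations have to be present at once.

We therefore place the $j$-th smoothing near its own rotated copy of the singular hypersurface. These copies cross each other, which causes two difficulties. First, the metric has to be corrected along one copy without disturbing those that cross it. This can be done by an explicit formula (Lemma \ref{lem_force}). Second, and more seriously, crossing usually contradicts minimality, since one can exchange pieces and round off the corners. We remove this obstruction by attaching a twisted handle, after which the crossing locus no longer separates. Then we stretch the metric transversally to the family. The main estimate (Proposition \ref{prop_compare}) says that in the stretched metric the area of a competitor is bounded below in terms of a single member of the family, uniformly in the topology of that member. Minimality is thereby reduced to an inequality for functions of one real variable.

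Several ingredients have predecessors. Singular homological minimizers were first obtained through changes of the metric by Smale \cite{Smale}. The use of barriers to carry information from a Jacobi field down to the axis of a cylindrical cone is due to Sz\'ekelyhidi \cite{Sz}, see also \cite{ES}. Our barriers are modifications of the function used by De Philippis--Paolini \cite{DP}. The reduction to graphical competitors via regularity theory follows White \cite{White_minimax} and Morgan--Ros \cite{MR}.

Section \ref{sec_prelim} collects notation and background. In Section \ref{sec_tubes} we construct the smoothings, and in Section \ref{sec_family} the one-sided family. Section \ref{sec_proof} combines the two. The barrier computations are in the appendix.

\section{Notation and preliminaries}\label{sec_prelim}

\subsection{Minimizers}\label{sec_facts}
A \emph{cycle} is a codimension one flat cycle mod $2$ of finite mass. We write $|Z|_g$ for its area. Two cycles are homologous if they differ by the boundary of a set of finite perimeter. Locally, a minimizing cycle is the boundary of a perimeter-minimizing set, which we take to be open. We use the following facts.

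\begin{enumerate}
\item[(F1)] If a sequence of uniformly Lipschitz metrics converges uniformly, then minimizers subconverge to a minimizer. The areas converge, the supports converge in the Hausdorff sense, and the convergence is $C^1$ near points where the limit is smooth \cite{Giusti,Tamanini}. For a fixed smooth metric it is smooth near such points.
\item[(F2)] The restriction of a smooth function $\Phi$ to the support of a stationary codimension one varifold has no local minimum at a point where $\nabla\Phi\neq0$ and $\Div(\nabla\Phi/|\nabla\Phi|)<0$. Similarly, if $E$ minimizes perimeter among sets that agree with $E_0$ outside a strictly mean convex domain $T$, then $\partial E\cap\partial T\subset\partial E_0$. See \cite{SW,White_max}.
\item[(F3)] If $E\subset E'$ are perimeter-minimizing and their boundaries have a common point, then the boundaries share a relatively open piece in every neighborhood of this point \cite{Simon_max}.
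\end{enumerate}

\subsection{A circle of Simons cones}
Let $g_0$ be the round metric on $\Sph^9\subset\R^4\times\R^4\times\R^2$. We use coordinates $(x,y,w)$, write $w=|w|e^{i\theta}$, and set
\[
r=(|x|^2+|y|^2)^{1/2},\qquad f=|x|^4-|y|^4 .
\]
Inside $\Sph^9$ we consider the circle $\Gamma=\{r=0\}$, the tubes $T_s=\{r<s\}$, and the hypersurface $S=\{f=0\}$. For small $s$ the tubes are strictly mean convex. The hypersurface $S$ is minimal, with singular set $\Gamma$.

On $S$ we have $|\nabla f|=2r^3$. On functions of $(r,\theta)$ the Jacobi operator of $S$ is
\[
L_S=(1-r^2)\partial_r^2+\Big(\frac6r-8r\Big)\partial_r+\frac{\partial_\theta^2}{1-r^2}+\frac6{r^2}+8 .
\]
Hence $L_S(r^{-3}F)=r^{-3}\mathcal LF$, where
\begin{equation}\label{eq_L}
\mathcal L=(1-r^2)\partial_r^2-2r\partial_r+\frac{\partial_\theta^2}{1-r^2}+20 .
\end{equation}
In other words, up to a positive factor, $\mathcal LF$ is the linearized mean curvature of $\{f=\eps F\}$ in the direction of $\nabla f$.

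\subsection{Barriers}
The following lemma is proved in the appendix.

\begin{lemma}\label{lem_barrier}
There are $\gamma,b_0\in(0,1)$ such that for all $k>0$ and $w_0\in\R^2$ the functions
\begin{align*}
\Phi_1&=f+k\big(|y|^{2\gamma}+|w-w_0|^2\big),\\
\Phi_2&=f-2k|y|^2+\tfrac{k}{25}|w-w_0|^2
\end{align*}
on $\R^{10}$ satisfy $\nabla\Phi_i\ne0$ and $\Div(\nabla\Phi_i/|\nabla\Phi_i|)<0$ wherever $\Phi_i<0$ and $|y|^2\le b_0$.
\end{lemma}

We apply it to cones over stationary varifolds in $T_s$, in the domains
\[
D(s,l,w_0)=\{X=(x,y,w)\,:\,X/|X|\in T_s,\ |w-w_0|<l\},
\]
where $|w_0|=1$, $l\le\frac12$ and $s$ is small. In such a domain $\frac12\le|X|\le2$, and $\theta$ differs from the argument of $w_0$ by at most $2l$. By (F2), if $\Phi_i\ge0$ where the closure of the cone meets $\partial D$, then $\Phi_i\ge0$ on the cone in $D$.

\section{Minimizing tubes with large topology}\label{sec_tubes}

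\subsection{An a priori estimate}

\begin{proposition}\label{prop_apriori}
For all sufficiently small $\rho>0$ there is $C<\infty$ with the following property. Let $Z$ be the closure of the support of a stationary $8$-varifold in $T_{10\rho}$. If $|f|\le\eps$ on $Z\cap\partial T_{10\rho}$, where $\eps\ge0$, then $|f|\le C\eps r^{2\gamma}$ on $Z$.
\end{proposition}

\begin{proof}
Let $s=10\rho$ and $A=\sup_Z|f|$, which we may assume positive. Put $k=64A+16\eps(8/s^2)^\gamma$, and consider $\Phi_1$ on the cone over $Z$ in $D(s,\frac12,w_0)$.

Where $|w-w_0|=\frac12$ we have $\Phi_1\ge-16A+k/4\ge0$. On the rest of the boundary $f\ge-16\eps$, and $|y|^2\ge s^2/8$ if $f<0$. So $\Phi_1\ge0$ on the boundary, and hence inside. Evaluating at $w=w_0$, where $|X|\ge1$, and varying $w_0$ gives $f\ge-kr^{2\gamma}$ on $Z$. Exchanging $x$ and $y$ gives $|f|\le kr^{2\gamma}$.

In particular $A\le 64s^{2\gamma}A+16\cdot8^\gamma\eps$. For small $s$ this yields $A\le C\eps$, and thus $k\le C\eps$.
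\end{proof}

We fix such a $\rho\le10^{-3}$ once and for all.

\subsection{The smoothings}

\begin{proposition}\label{prop_tube}
The hypersurface $S$ is minimizing in $T_{10\rho}$. Moreover, for each integer $j\ge1$ and all sufficiently small $\eps>0$ there is a smooth closed connected embedded hypersurface $P_{j,\eps}\subset\Sph^9$ such that:
\begin{enumerate}
\item $P_{j,\eps}$ is minimizing in $T_{7\rho}$ and agrees with $S$ outside $T_{8\rho}$;
\item $\chi(P_{j,\eps})=2j$;
\item as $\eps\to0$, $P_{j,\eps}$ converges to $S$ in area, in the Hausdorff sense, and smoothly away from $\Gamma$.
\end{enumerate}
\end{proposition}

\begin{proof}
Minimize perimeter in $T_{11\rho}$ among sets that agree with $E_0=\{f>\eps\cos j\theta\}$ outside $T_{10\rho}$. Unions of minimizers are minimizers, so there is a largest one, $E$. It is invariant under $O(4)\times O(4)$, under $\theta\mapsto-\theta$ and under $\theta\mapsto\theta+2\pi/j$. Let $P=\partial E\cap T_{10\rho}$. The singular set of $P$ has dimension at most one, so by symmetry it lies in $\Gamma$.

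By (F2) and Proposition \ref{prop_apriori},
\begin{equation}\label{eq_decay}
|f|\le C\eps r^{2\gamma}\quad\text{on }P .
\end{equation}
Hence $\{f>C\eps\}\subset E\subset\{f\ge-C\eps\}$. For $\eps=0$ this shows that $S$ is minimizing. For $\eps\to0$ it shows, by (F1), that $P\to S$ smoothly on compact subsets of $T_{10\rho}\setminus\Gamma$.

\emph{Step 1: the linearized solution.} By \eqref{eq_decay} and elliptic estimates, the functions $\eps^{-1}f|_P$ subconverge, locally smoothly in $\{0<r<10\rho\}$, to a solution $F(r,\theta)$ of $\mathcal LF=0$ with $|F|\le Cr^{2\gamma}$.

The functions $q_i=100i\rho^2-r^2$, $i=1,2$, satisfy $\mathcal Lq_i\le-1$ for $r\le10\rho$. Fix $K=K(j)$ large. For small $\eps$ and bounded $t\ge0$ the hypersurfaces
\[
f=\eps\big(\cos j\theta\pm(Kq_1+tq_2)\big)
\]
are strict upper and lower barriers in $\{5\rho\le r\le10\rho\}$. Decreasing $t$ to $0$ and using (F2) gives $|F-\cos j\theta|\le Kq_1$ there.

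Thus $F$ has boundary values $0$ at $r=0$ and $\cos j\theta$ at $r=10\rho$. Since $q_2$ is a positive supersolution, the Dirichlet problem for $\mathcal L$ has at most one solution on any subdomain. Separating variables, we conclude that
\begin{equation}\label{eq_F}
F=F_j(r)\cos j\theta,\qquad F_j(r)\ge c_jr
\end{equation}
for some $c_j>0$. In particular the limit does not depend on the subsequence.

\emph{Step 2: $P$ crosses the axis.} Let $l=1/(4j)$, let $A=C\eps$ be the bound for $|f|$ on $P$ from \eqref{eq_decay}, and let $k=800A/l^2$. Choose $s\le\min(\rho,l/20)$, independent of $\eps$, so small that $8ks^2\le c_j\eps s/4$. By \eqref{eq_F}, for small $\eps$ we have
\[
f\ge8ks^2\quad\text{on }P\cap\partial T_s\cap\{|\theta|\le1/j\}.
\]
Let $w_0=e^{i\theta_0}$ with $|\theta_0|\le1/(2j)$, and consider $\Phi_2$ on the cone over $P$ in $D(s,l,w_0)$. Where $|w-w_0|=l$ we have $\Phi_2\ge-16A-8ks^2+32A\ge0$. On the rest of the boundary,
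\[
\Phi_2(X)\ge|X|^4\big(f(X/|X|)-8ks^2\big)\ge0 .
\]
So $\Phi_2\ge0$ inside as well. Evaluating at $w=w_0$ shows that in the wedge $T_s\cap\{|\theta|<1/(2j)\}$ the connected set $\{f\le0\}\setminus\Gamma$ misses $P$. It contains points outside $\overline E$, so it misses $\overline E$. By (F3), applied to $E\subset\{f>0\}$, the part of $\Gamma$ in the wedge also misses $\overline E$.

In the same way, with $x$ and $y$ exchanged, the point $\theta=\pi/j$ of $\Gamma$ lies in $E$. Hence $P$ meets $\Gamma$ in the sector $\{0<\theta<\pi/j\}$, and not on its walls.

\emph{Step 3: monotonicity.} We work modulo rotation by $2\pi/j$. For $0<\theta_0<\pi/j$, the reflection $\iota:\theta\mapsto2\theta_0-\theta$ exchanges $W=\{\theta_0<\theta<\theta_0+\pi/j\}$ with the complementary sector. Let $E'$ be equal to $E\cup\iota E$ in $W$ and to $E\cap\iota E$ elsewhere. This polarization preserves volume and does not increase perimeter. It leaves $E_0$ unchanged, because $\cos j\theta\le\cos j(2\theta_0-\theta)$ in $W$. So $E'$ is a minimizer with the same volume as the largest one, and $E'=E$. As $\theta_0$ was arbitrary, $1_E$ is nondecreasing in $\theta$ on the sector $\{0<\theta<\pi/j\}$.

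The set $(P\cap T_{9\rho})\setminus\Gamma$ is connected. Indeed, each component is stationary in $T_{9\rho}$, since $\Gamma$ has codimension seven in $P$. By (F2) each component therefore reaches the connected graphical region $P\cap\{8\rho<r<9\rho\}$.

Let $v=\langle\partial_\theta,\nu\rangle$, where $\nu$ is the inner normal of $E$. This Jacobi field is analytic, nonnegative in the sector, and by \eqref{eq_F} not identically zero. By the strong maximum principle $v>0$ on $(P\cap T_{9\rho})\setminus\Gamma$ in the sector. Together with monotonicity, this shows that each orbit of $\partial_\theta$ in $T_{9\rho}\setminus\Gamma$ meets $P$ at most once in the sector. By (F3), applied to $E$ and its rotations, the same is true for $\Gamma$. So $P\cap\Gamma$ consists of exactly $2j$ points.

\emph{Step 4: smoothness.} Let $z$ be the point of $P\cap\Gamma$ in the sector, and let $B$ be a small ball around it. Then $v\ge c>0$ on $P\cap\partial B$. The function $v$ is bounded and superharmonic on $P\cap B\setminus\{z\}$, and $z$ has zero capacity, so $v\ge c$ throughout. Consequently $\partial_\theta1_E\ge c'|D1_E|$ near $z$. Thus $P$ is a Lipschitz graph near $z$ by \cite[Thm. 4.8]{Giusti}, and it is smooth by De Giorgi--Nash.

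We obtain $P_{j,\eps}$ by cutting off the graph function of $P$ over $S$ between $r=7\rho$ and $r=8\rho$, using a function of $r$. Properties (1) and (3) follow from the construction and (F1). The circle action $(x,y,w)\mapsto(e^{it}x,e^{it}y,w)$ preserves $P_{j,\eps}$ and has $2j$ fixed points on it, which gives (2).
\end{proof}

\section{A family of one-sided hypersurfaces}\label{sec_family}

\subsection{Attaching a twisted handle}\label{sec_handle}
Write $x=(x',x'')\in\R^2\times\R^2$, and let $R_\delta$ be the rotation
\[
(x',w)\mapsto(x'\cos\delta-w\sin\delta,\ x'\sin\delta+w\cos\delta).
\]
Then $S_\delta=R_\delta S$ is the zero set of
\[
Q_\delta=|x'\cos\delta+w\sin\delta|^2+|x''|^2-|y|^2 .
\]
Throughout, $|\delta|\le\delta_0$, where $\delta_0<\rho/2$ will be decreased finitely many times. Let $U=\{2\rho<r<9\rho\}$.

\begin{lemma}\label{lem_roots}
At each point of $\overline U$ the function $\delta\mapsto Q_\delta$ has at most two zeros, counted with multiplicity. Distinct $S_\delta$ are transverse in $\overline U$.
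\end{lemma}

\begin{proof}
We have $Q_\delta=c_0+c_1\cos2\delta+c_2\sin2\delta$ with $2c_1=|x'|^2-|w|^2\ne0$, which gives the first claim. At a point of $S_\delta\cap S_{\delta'}\cap\overline U$ the Euclidean gradients of $Q_\delta$ and $Q_{\delta'}$ are tangent to the sphere and have the same nonzero $y$-component. If they are parallel, they are therefore equal. But $Q_\delta-Q_{\delta'}$ is a nondegenerate quadratic form in $(x',w)$, and $w\ne0$.
\end{proof}

Since $\partial_\delta Q_\delta|_{\delta=0}=2x'\cdot w$, near any point of $S$ with $x'\cdot w\ne0$ the $S_\delta$ are the level sets $\{\tau=\delta\}$ of a smooth function $\tau$ without critical points. Pick two points of $S\cap\{r=\frac12\}$ at which $x'\cdot w$ has opposite signs. Around each, choose a small chart $(\xi,\tau)\in\{|\xi|<3,\ |\tau|<6\tau_0\}$, with $\xi\in\R^8$ constant along the gradient lines of $\tau$. In these charts the metric has the form
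\begin{equation}\label{eq_form}
e^{2\lambda}d\tau^2+h_\tau .
\end{equation}
For any metric of this form, the level sets of $\tau$ are minimal if and only if the volume form of $h_\tau$ is independent of $\tau$.

Remove from both charts the same smooth convex body, chosen to agree with $\{|\xi|<1\}$ in the slab $\{|\tau|\le2\tau_0\}$, and identify the two boundaries by the identity. After reflecting $\xi$ in one chart if necessary, the result is
\[
N\cong\Sph^8\times\Sph^1 .
\]
The two slabs join to form a \emph{handle} $\Sph^7\times(-2,2)\times(-2\tau_0,2\tau_0)$, with middle coordinate $\pm(|\xi|-1)$ and last coordinate $\tau$.

On the handle, interpolate between the two functions $\lambda$ and between the two families $h_\tau$. Then rescale $h_\tau$ conformally so that its volume form equals that of $h_0$. This changes nothing near the two ends. Let $\hat g$ be a metric on $N$ that agrees with the result for $|\tau|\le\tau_0$, and with $g_0$ outside the charts.

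The $S_\delta$ give rise to $\hat g$-minimal hypersurfaces $\Sigma_\delta\subset N$, equal to $\{\tau=\delta\}$ in the handle. They all have the same area $\mathcal A$. We write $\Sigma=\Sigma_0$. We regard $T_{11\rho}$ as a subset of $N$, and write $\{r\ge s\}$ for $N\setminus T_s$.

At the two chosen points $\nabla\tau$ points to opposite sides of $S$. Hence $\Sigma$ is one-sided, and so it represents the nonzero class in $H_8(N;\Z_2)$. The piece
\[
\Omega=\Sigma\cap\{r\ge2\rho\}
\]
is also connected and one-sided, so $N\setminus(\Sigma\cup\overline T_{2\rho})$ is connected.

Let $J$ be the normal velocity of the family $\Sigma_\delta$ at $\delta=0$. It is a section of the normal bundle of $\Sigma\setminus\Gamma$, and its zero set has measure zero. The sets $S\cap\{r>2\rho,\ \pm x'\cdot w>0\}$ are connected, and the handle joins them. Therefore
\begin{equation}\label{eq_connected}
\Omega'=\Sigma\cap\{r>2\rho,\ J\ne0\}\quad\text{is connected.}
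\end{equation}

We identify a tubular neighborhood of $\Sigma\cap\{r\ge\rho/8\}$ with a neighborhood of the zero section in the $\hat g$-normal bundle, by a map whose differential along $\Sigma$ is the identity. We arrange that $r$ is constant on the fibers in $T_{10\rho}$, and that $\{\tau=\delta\}$ is the graph of $\delta J$ in the handle. Graphs refer to this identification, and norms and integrals on $\Sigma$ refer to $\hat g$.

Finally, fix a smooth function $\omega\ge0$ with compact support in $\Sph^7\times(-2,2)$ and $\int_\Sigma\omega=1$. For a normal section $v$ put
\[
\ell(v)=\int_\Sigma\omega\,\frac vJ .
\]

\subsection{Stretching the metric}

\begin{lemma}\label{lem_poincare}
For every $\kappa>0$ there is $0\le\zeta\in C_c^\infty(\Omega')$ such that all normal sections $v\in H^1(\Omega)$ with $\ell(v)=0$ satisfy
\[
\int_\Omega|v|^2\le\kappa\int_\Omega\Big(|\nabla v|^2+\zeta\,|\nabla(v/J)|^2\Big).
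\]
\end{lemma}

\begin{proof}
Otherwise, take $\zeta_i\to\infty$ locally uniformly on $\Omega'$, and counterexamples $v_i$ of unit $L^2$-norm. They are bounded in $H^1$, so they subconverge in $L^2$ to some $v\ne0$ with $\ell(v)=0$ and $\nabla(v/J)=0$ on $\Omega'$. By \eqref{eq_connected} the function $v/J$ is constant, and then $\ell(v)=0$ forces $v=0$.
\end{proof}

Extend $\zeta$ to a nonnegative smooth function on $N$, supported in $\{r>2\rho\}$ and in a small neighborhood of its support in $\Sigma$, where $\tau$ is defined. Set
\begin{equation}
g=\hat g+\zeta\,d\tau^2 .
\end{equation}
In terms of \eqref{eq_form} this only changes $\lambda$. So, after decreasing $\delta_0$, all $\Sigma_\delta$ are $g$-minimal with area $\mathcal A$. Also $g\ge g_0$ in $T_{10\rho}$, and $g=g_0$ near $\overline T_{2\rho}$.

The next proposition is the main estimate. It makes no assumption about the topology of $M$ or $Z$ near $\Gamma$.

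\begin{proposition}\label{prop_compare}
If $\kappa$ is small enough, there are $\sigma>0$ and $C_0<\infty$ with the following property. Let $g'$ be a smooth metric with $\|g'-g\|_{C^3}\le\sigma$ and $g'=g_0$ in $T_{2\rho}$. Let $M$ and $Z$ be cycles which in $\{r\ge\rho/8\}$ are the graphs of sections $m$ and $u$ with
\[
\|m\|_{C^3}\le\sigma,\qquad\|u\|_{C^1}\le\sigma,\qquad\ell(m)=\ell(u).
\]
Suppose that $M$ is $g_0$-minimizing in $T_{6\rho}$ and that $Z$ is stationary in $T_{2\rho}$. Then
\[
|Z|_{g'}\ge|M|_{g'}-C_0h^2,\qquad\text{where }h=\sup_{M\setminus T_{2\rho}}|H_{g'}| .
\]
\end{proposition}

\begin{proof}
Constants $c,C$ are independent of $\kappa$, and constants $C'$ may depend on it. We write $o(1)$ for quantities that tend to zero with $\sigma$ when $\kappa$ is fixed. Put $v=u-m$ and $D=|Z|_{g'}-|M|_{g'}$. We may assume $D\le0$. All integrals are over subsets of $\Sigma$. Let
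\[
\mu=\int_{\rho/2\le r\le2\rho}|v|,\qquad
e^2=\int_{r\ge\rho}\Big(|v|^2+|\nabla v|^2+\zeta|\nabla(v/J)|^2\Big).
\]

Let $F_{g'}$ be the area integrand for graphs, and let
\[
\mathcal R_{g'}(z)=F_{g'}(m+z)-F_{g'}(m)-DF_{g'}(m)z
\]
be its Taylor remainder. For sections $z$ of $C^1$-norm $O(\sigma)$ we have, pointwise,
\begin{equation}\label{eq_taylor}
\begin{aligned}
\mathcal R_{g'}(z)&=q(z)+\tfrac12\zeta|\nabla(z/J)|^2+o(1)(|z|^2+|\nabla z|^2),\\
\mathcal R_{g_0}(z)&=q(z)+o(1)(|z|^2+|\nabla z|^2)\qquad\text{in }T_{6\rho}.
\end{aligned}
\end{equation}
Here $q(z)=\frac12|\nabla z|^2+O(|z||\nabla z|+|z|^2)$ is the quadratic part of $F_{\hat g}$ at the zero section. It does not depend on $\kappa$.

Let $\eta=\eta(r)\in[0,1]$ be a cutoff function which equals $1$ for $r\le\rho/2$ and $0$ for $r\ge4\rho$. Let $Z_\eta$ be equal to $Z$ in $T_{\rho/2}$ and to the graph of $m+\eta v$ elsewhere. Since $H_8(T_{6\rho};\Z_2)=0$, it is a competitor for $M$ in $T_{6\rho}$. Hence
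\[
X_\eta:=|Z_\eta\cap T_{6\rho}|_{g_0}-|M\cap T_{6\rho}|_{g_0}\ge0 .
\]
In $D-X_\eta$ the contributions from $T_{\rho/2}$ cancel. When we integrate the linear terms by parts, the boundary terms at $r=\rho/2$ cancel too. As $M$ is $g_0$-minimal in $T_{6\rho}$, we obtain
\begin{equation}\label{eq_basic}
D\ge X_\eta+\int_{r\ge\rho/2}\big(\mathcal R_{g'}(v)-\mathcal R_{g_0}(\eta v)\big)-C'he .
\end{equation}
We use this with two different cutoff functions.

\emph{Step 1: $\mu$ controls $e$.} In $\{\rho/8<r<2\rho\}$ both graphs are minimal. So $v$ solves a linear elliptic equation there, whose coefficients are uniformly smooth on compact subsets. Hence $\|v\|_{C^1}\le C\mu$ on $\{3\rho/4\le r\le\rho\}$.

Take $\eta=1$ for $r\le3\rho/4$ and $\eta=0$ for $r\ge\rho$. Then \eqref{eq_taylor} and \eqref{eq_basic} give
\[
D\ge\tfrac14e^2-C\int_{r\ge\rho}|v|^2-C\mu^2-C'he .
\]
By Lemma \ref{lem_poincare},
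\begin{equation}\label{eq_small}
\int_\Omega|v|^2\le\kappa e^2 .
\end{equation}
By interpolation, $\int_{\rho\le r\le2\rho}|v|^2\le te^2+C(t)\mu^2$ for every $t>0$. So for small $\kappa$,
\begin{equation}\label{eq_step1}
D\ge\tfrac18e^2-C\mu^2-C'h^2,\qquad\text{and thus}\qquad e\le C\mu+C'h .
\end{equation}
It remains to show that $\mu\le C'h$.

\emph{Step 2: a competitor with small excess.} From now on take $\eta=1$ for $r\le3\rho$. The integrand in \eqref{eq_basic} then vanishes for $r\le2\rho$. On $\Omega$ it is at least
\[
-C(|v||\nabla v|+|v|^2)-o(1)|\nabla v|^2 .
\]
Using $D\le0$ and \eqref{eq_small}, we get for small $\sigma$
\begin{equation}\label{eq_step2}
X_\eta\le C\kappa^{1/2}e^2+C'h^2 .
\end{equation}

\emph{Step 3: the excess controls $\mu$.} In $T_{6\rho}$ the normal bundle is trivial, so $z=\eta v$ is a function. Take the union and the intersection of the sets bounded by $Z_\eta$ and $M$ in $T_{6\rho}$. Their boundaries are competitors for $M$, given in $\{r\ge\rho/8\}$ by the graphs of $m+z_+$ and $m-z_-$. Their area excesses over $M$ are nonnegative and add up to at most $X_\eta$.

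Fix a $C^2$ function $\psi(r)$ supported in $[\rho/4,5\rho]$, with $\psi=(r-\rho/4)^k$ on $[\rho/4,2\rho]$ for a large constant $k$. Comparing $M$ with the competitor that has graph function $m+z_++t\psi$, we find for small $|t|$ that
\[
0\le X_\eta+tB+Ct^2,\qquad B=\int\big(DF_{g_0}(m+z_+)-DF_{g_0}(m)\big)\psi .
\]
Since $X_\eta=o(1)$, this gives $|B|\le CX_\eta^{1/2}$.

We can write $B=\int b(z_+,\psi)$, with the bilinear integrand
\[
b=\int_0^1D^2F_{g_0}(m+tz)\,dt .
\]
Its coefficients are $o(1)$-close in $C^0$ to those of $D^2F_{g_0}(0)$, and they are bounded in $C^1$ on $\{\rho/4\le r\le3\rho/2\}$. Interpolate from $b$ to $D^2F_{g_0}(0)$ between $r=\rho$ and $r=3\rho/2$, and integrate by parts. This yields
\[
B=-\int z_+\,\tilde L\psi+o(1)e,
\]
where $\tilde L$ is a uniformly elliptic operator with bounded coefficients. For $k$ large, $\tilde L\psi\ge0$ on $\{r\le2\rho\}$ and $\tilde L\psi\ge c$ on $\{\rho/2\le r\le2\rho\}$.

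The same argument applies to $z_-$. Adding the two results and using \eqref{eq_small} and \eqref{eq_step2}, we obtain
\[
\mu\le CX_\eta^{1/2}+C\int_\Omega|v|+o(1)e\le C\kappa^{1/4}e+C'h .
\]
For small $\kappa$, this and \eqref{eq_step1} imply $\mu\le C'h$.
\end{proof}

We now fix $\kappa$, and with it $g$, $\sigma$ and $C_0$.

\subsection{Reduction to graphical competitors}
Multiplying a metric on $N$ by $\phi^{1/4}$ multiplies the area element of hypersurfaces by $\phi$.

\begin{proposition}\label{prop_local}
For every $\sigma_1>0$ there are $\sigma_2>0$ and a smooth function $\phi\ge1$ on $N$, equal to $1$ near $\Sigma\cup\overline T_{2\rho}$, with the following property. If $\|g'-g\|_{C^3}\le\sigma_2$, then in $\{r\ge\rho/8\}$ every minimizer in the class of $\Sigma$ for the metric $\phi^{1/4}g'$ is a graph of $C^1$-norm at most $\sigma_1$.
\end{proposition}

\begin{proof}
Areas, volumes and distances refer to $g$. Let $V=N\setminus(\Sigma\cup\overline T_{2\rho})$ and $d=\dist(\cdot,N\setminus V)$. We claim that for large $k$ the cycle $\Sigma$ is the only minimizer of $\int_Z(1+kd)$ in its class.

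Let $Z=\Sigma+\partial W$. Replacing $W$ by its complement if necessary, we may assume $|W\cap V|\le\frac12|V|$. On a Lipschitz domain, the $L^1$ Poincar\'e inequality holds with the gradient weighted by the distance to the boundary \cite{BoSt}. Since $V$ is connected and is a finite union of Lipschitz domains, it follows that
\begin{equation}\label{eq_hardy}
|W\cap V|\le C\int_Zd .
\end{equation}

Choose a generic $s\in(3\rho,4\rho)$ with $|W\cap\partial T_s|\le C|W\cap V|$. In $T_{10\rho}$ the cycle $\Sigma$ is $g_0$-minimizing, and $g\ge g_0$ with equality on the tangent spaces of $\Sigma$. Hence
\[
|\Sigma\cap T_s|\le|Z\cap T_s|+|W\cap\partial T_s| .
\]
For the exterior, let $Y$ be a vector field on $\{r\ge3\rho\}\setminus\Sigma$ with $|Y|\le1$ and bounded divergence, which equals $\nabla\dist(\cdot,\Sigma)$ near $\Sigma$. At almost every point of $\Sigma\setminus Z$, the set $W$ occupies exactly one side of $\Sigma$. So the divergence theorem on $W\setminus(\Sigma\cup T_s)$ gives
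\[
|\Sigma\setminus T_s|\le|Z\setminus T_s|+|W\cap\partial T_s|+C|W\cap V| .
\]
Adding these inequalities and using \eqref{eq_hardy}, we get $|\Sigma|\le\int_Z(1+Cd)$.

If $k>C$ and $Z$ is a minimizer, it follows that $\int_Zd=0$. By \eqref{eq_hardy}, $Z=\Sigma$ outside $\overline T_{2\rho}$. Then $Z$ is $g_0$-minimizing in $T_{10\rho}$, and Proposition \ref{prop_apriori} with $\eps=0$ shows that $Z=\Sigma$. This proves the claim.

Mollifying $1+k(d-1/i)_+$ gives smooth functions $\phi_i\ge1$, equal to $1$ near $N\setminus V$. They are uniformly Lipschitz and converge uniformly to $1+kd$. If $g_i\to g$ in $C^3$, then by the claim and (F1), minimizers for $\phi_i^{1/4}g_i$ converge to $\Sigma$ in the Hausdorff sense, and in $C^1$ away from $\Gamma$. So $\phi=\phi_i$ and $\sigma_2=1/i$ have the required property for large $i$.
\end{proof}

\section{Proof of Theorem \ref{thm_main}}\label{sec_proof}

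\subsection{Correcting the mean curvature at a crossing}

\begin{lemma}\label{lem_force}
Let $\alpha,\beta$ be smooth functions with linearly independent differentials on a $9$-manifold with metric $G$. Let $\nu=\nabla\alpha/|\nabla\alpha|$, let $\Pi$ be the orthogonal projection onto $\ker d\beta$, and put
\[
\Theta=\Pi\nu\otimes\Pi\nu-\tfrac18|\Pi\nu|^2\,\Pi .
\]
For any smooth function $\psi$, the metric $\tilde G=G(e^{\alpha\psi\Theta}\cdot,\cdot)$ has the following properties.
\begin{enumerate}
\item Each level set of $\beta$ has the same area element and the same mean curvature for $\tilde G$ as for $G$.
\item Along $\{\alpha=0\}$ we have $\tilde G=G$, and the mean curvature $H=\Div\nu$ changes to $H-\frac7{16}\psi|\nabla\alpha||\Pi\nu|^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The endomorphism $\Theta$ is symmetric and trace-free, and $\Theta\nabla\beta=0$. So the volume form, the divergence operator and the unit normal of the level sets of $\beta$ are unchanged. This gives (1). The new unit normal of the level sets of $\alpha$ is
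\[
\nu-\alpha\psi\big(\Theta\nu-\tfrac12\langle\Theta\nu,\nu\rangle\nu\big)+O(\alpha^2).
\]
Its divergence along $\{\alpha=0\}$ is $H-\frac12\psi|\nabla\alpha|\langle\Theta\nu,\nu\rangle$. Since $\langle\Theta\nu,\nu\rangle=\frac78|\Pi\nu|^4$, we get (2).
\end{proof}

\subsection{Inserting the smoothings}
We choose the remaining parameters in the following order.

Decrease $\delta_0$ so that in $\{r\ge\rho/8\}$ each $\Sigma_\delta$ is a graph of $C^3$-norm at most $\sigma/2$. Choose $\sigma_1\le\sigma$ such that $\|u\|_{C^1}\le\sigma_1$ implies $|\ell(u)|\le\delta_0$. Let $\phi$ and $\sigma_2\le\sigma$ be given by Proposition \ref{prop_local}. Choose $\delta_*\in(0,\delta_0)$ such that $\phi=1$ near $\Sigma_\delta$ for $0\le\delta\le\delta_*$. Set
\[
\delta_j=4^{-j}\delta_*,\quad K_j=[\tfrac12\delta_j,\tfrac32\delta_j]\quad(j\ge1),\qquad I_j=[-\delta_0,\tfrac32\delta_{j+1}]\quad(j\ge0).
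\]
Then $K_j\subset I_{j-1}\setminus I_j$. Fix $\vartheta>0$ with $\vartheta+C_0\vartheta^2\le1$, and let $\vartheta_j=(1-2^{-j-1})\vartheta$.

Let $p\ge0$ be a smooth function with compact support in $(-\tau_0,\tau_0)$. We require that its zero set in $[-\delta_0,\delta_0]$ is $[-\delta_0,0]\cup\{\delta_1,\delta_2,\ldots\}$, and that $p''(\delta_j)>0$ for all $j\ge1$. Put
\[
G_0=(1+\omega\,p(\tau))^{1/4}g,
\]
where the factor equals $1$ outside the handle. Then $|\Sigma_\delta|_{G_0}=\mathcal A+p(\delta)$, and the mean curvature of $\Sigma_\delta$ is bounded by $C|p'(\delta)|$. Since $p\ge0$, we have $|p'|^2\le2\|p''\|_\infty\,p$. After multiplying $p$ by a small constant we may therefore assume that this mean curvature is bounded by $\vartheta_0\sqrt{p(\delta)}$, and that $\|G_0-g\|_{C^3}\le\sigma_2/2$.

We will choose numbers $\eps_j>0$ and metrics $G_j$ inductively. For $\delta\in K_i$ with $i\le j$, let $M^\delta_j\subset N$ be equal to $R_\delta P_{i,\eps_i}$ in $T_{9\rho}$ and to $\Sigma_\delta$ elsewhere. For all other $\delta\in[-\delta_0,\delta_0]$ let $M_j^\delta=\Sigma_\delta$. Each $M_j^\delta$ is homologous to $\Sigma$, and is $g_0$-minimizing in $T_{6\rho}$. We write $M_j=M_j^{\delta_j}$.

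\begin{proposition}\label{prop_induction}
There are $\eps_j$ and $G_j$ such that for all $j\ge1$:
\begin{enumerate}
\item $G_j=g_0$ near $\overline T_{2\rho}$, and $\|G_j-G_{j-1}\|_{C^{j+2}}\le2^{-j-1}\sigma_2$. Moreover $\phi=1$ on $M_j$, and in $\{r\ge\rho/8\}$ each $M_j^\delta$ is a graph of $C^3$-norm at most $\sigma$.
\item In $\overline U$ the hypersurfaces $M_1,\ldots,M_j$ are transverse to each other and to all $\Sigma_\delta$ with $\delta\in I_j$. At each point of $\overline U$, the number of $M_1,\ldots,M_j$ through the point plus the number of zeros of $\delta\mapsto Q_\delta$ in $I_j$, counted with multiplicity, is at most two.
\item For all $\delta\in[-\delta_0,\delta_0]$,
\[
\big||M_j^\delta|_{G_j}-\mathcal A-p(\delta)\big|\le\vartheta_j\,p(\delta),\qquad
\sup_{M_j^\delta\setminus T_{2\rho}}|H_{G_j}|\le\vartheta_j\sqrt{p(\delta)} .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
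For $j=0$, property (2) is Lemma \ref{lem_roots}, and (3) was arranged above. Suppose that stage $j-1$ is complete. By (3), the hypersurfaces $M_1,\ldots,M_{j-1}$ and $\Sigma_{\delta_j}$ are $G_{j-1}$-minimal with area $\mathcal A$. We construct $G_j$ for each small $\eps=\eps_j$, in such a way that $G_j\to G_{j-1}$ smoothly as $\eps\to0$.

\emph{Step 1: making $M_j$ minimal.} The $G_{j-1}$-mean curvature of $M_j$ is supported in a compact subset of $U$ that is independent of $\eps$. By Proposition \ref{prop_tube} it tends to zero smoothly as $\eps\to0$.

Call $M_1,\ldots,M_{j-1}$ and the $\Sigma_\delta$ with $\delta\in I_j$ \emph{protected}. Let $z\in\Sigma_{\delta_j}\cap U$. By (2) for $j-1$, at most one protected hypersurface passes through $z$, and if it is $\Sigma_\delta$, then $\delta$ is a simple zero. By (2) and Lemma \ref{lem_roots} it is transverse to $\Sigma_{\delta_j}$.

Hence, on some neighborhood of $z$ in $U$, there is a function $\beta$ whose level sets are transverse to $\Sigma_{\delta_j}$, such that each protected hypersurface meets the neighborhood in a level set or not at all. Indeed, if $z\in\Sigma_\delta$ with $\delta\in I_j$, we solve $Q_\beta=0$ by the implicit function theorem. If $z\in M_i$, we take a defining function of $M_i$. Otherwise any transverse function will do.

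For small $\eps$, a fixed finite collection of these neighborhoods covers the support of the mean curvature of $M_j$. Split the mean curvature with a fixed partition of unity, and remove the pieces one after another by Lemma \ref{lem_force}. Here $\alpha$ is a defining function of $M_j$ that converges smoothly to one of $\Sigma_{\delta_j}$, and $\psi$ is compactly supported and tends to zero smoothly. In the resulting metric $M_j$ is minimal, and the protected hypersurfaces keep their area and mean curvature.

\emph{Step 2: adjusting the area.} The area of $M_j$ is now $\mathcal A-a$, where $a\to0$ as $\eps\to0$. Fix $p_j\in C_c^\infty(K_j)$ equal to $1$ near $\delta_j$, and multiply the metric on the handle by $(1+a\,\omega\,p_j(\tau))^{1/4}$. This defines $G_j$. The protected hypersurfaces are unaffected, and $M_j$ is $G_j$-minimal with area $\mathcal A$.

\emph{Step 3: verification.} Property (1) holds for small $\eps$ by Proposition \ref{prop_tube}. Property (2) holds with $\Sigma_{\delta_j}$ in place of $M_j$, by the induction hypothesis and Lemma \ref{lem_roots}. It persists for small $\eps$, because $\overline U$ and $I_j$ are compact and, by Rolle's theorem, the number of zeros with multiplicity is upper semicontinuous.

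For (3) we compare stage $j$ with stage $j-1$. If $\delta\in I_j$, nothing has changed. Outside $I_j\cup K_1\cup\dots\cup K_j$ the function $p$ has a positive lower bound, while the changes of area and mean curvature tend to zero uniformly.

It remains to consider $\delta\in K_i$ with $i\le j$. At both stages the area inside $R_\delta T_\rho$ is independent of $\delta$. Outside $R_\delta T_\rho$, the hypersurfaces and metrics of stage $j$ converge smoothly to those of stage $j-1$, together with their $\delta$-derivatives. Thus the change of area tends to zero in $C^2(K_i)$. Likewise the change of mean curvature tends to zero in $C^1$, as a function of $\delta$ and the base point in $\Sigma$.

At both stages the hypersurface with parameter $\delta_i$ is stationary and has area $\mathcal A$. So the change of area vanishes to second order at $\delta_i$, and the change of mean curvature vanishes there. As $\eps\to0$ these changes are therefore $o(1)|\delta-\delta_i|^2$ and $o(1)|\delta-\delta_i|$. Since $p(\delta)\ge c_i|\delta-\delta_i|^2$ on $K_i$ and $\vartheta_j>\vartheta_{j-1}$, property (3) holds for small $\eps$.
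\end{proof}

\subsection{Conclusion of the argument}
The metrics $G_j$ converge smoothly to a metric $G$ with $\|G-g\|_{C^3}\le\sigma_2$ and $G=g_0$ in $T_{2\rho}$. For each $\delta$ the hypersurfaces $M_j^\delta$ are eventually equal to a fixed $M^\delta$. Property (3) holds for $M^\delta$ and $G$ with the constant $\vartheta$. We show that the metric
\[
\bar g=\phi^{1/4}G
\]
has the properties stated in Theorem \ref{thm_main}.

Let $Z$ be any $\bar g$-minimizer in the class of $\Sigma$. By Proposition \ref{prop_local}, in $\{r\ge\rho/8\}$ it is the graph of a section $u$ with $\|u\|_{C^1}\le\sigma_1$. Let $\delta=\ell(u)\in[-\delta_0,\delta_0]$. In the handle the graph function $m$ of $M^\delta$ equals $\delta J$, so $\ell(m)=\ell(u)$. Also $Z$ is $g_0$-stationary in $T_{2\rho}$, where $\bar g=g_0$. Hence Proposition \ref{prop_compare} gives
\[
|Z|_{\bar g}\ge|Z|_G\ge|M^\delta|_G-C_0\vartheta^2p(\delta)\ge\mathcal A+(1-\vartheta-C_0\vartheta^2)\,p(\delta)\ge\mathcal A .
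\]
On the other hand $|M_j|_{\bar g}=\mathcal A$, since $p(\delta_j)=0$ and $\phi=1$ on $M_j$. So every $M_j$ has least area in its class.

Finally, $M_j$ is obtained from a copy of $P_{j,\eps_j}$ by replacing two discs with $\Sph^7\times[0,1]$. It is therefore smooth, closed, connected and embedded, with $\chi(M_j)=2j-2$. This completes the proof of Theorem \ref{thm_main}.

\begin{proof}[Proof of Corollary \ref{cor_main}]
For $n+1\le8$ see \cite{SS,Edelen}. For $n+1\ge9$ let $Y$ be a flat torus of dimension $n-8$. Almost every slice $N\times\{y\}$ of a cycle homologous to $\Sigma\times Y$ is homologous to $\Sigma$. By the coarea formula such a cycle has area at least $\mathcal A|Y|$. So all $M_j\times Y$ are area-minimizing in $(N,\bar g)\times Y$, and in particular stable. Their total Betti numbers are at least $2j-2$.
\end{proof}

\begin{appendix}
\section{The barrier computations}

\begin{proof}[Proof of Lemma \ref{lem_barrier}]
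We may assume $w_0=0$. With $a=|x|^2$ and $b=|y|^2$, both functions have the form $\Phi=a^2-h(b)+\mu|w|^2$. Put $\beta=h'(b)/2$.

The Hessian of $\Phi$ has the radial eigenvalues $12a$ and $-4(\beta+bh'')$, the eigenvalues $4a$ and $-4\beta$ with multiplicity three each, and the double eigenvalue $2\mu$. The three components of $\nabla\Phi$ have squared lengths $16a^3$, $16b\beta^2$ and $4\mu^2|w|^2$. Hence
\begin{equation}\label{eq_M}
|\nabla\Phi|^3\Div\frac{\nabla\Phi}{|\nabla\Phi|}=64(P+\mu B)+4\mu^2|w|^2\,(24a-16\beta-4bh''+2\mu),
\end{equation}
where
\[
P=a^3(3a-4\beta-bh'')+3b\beta^2(2a-\beta),\qquad B=a^3+b\beta^2 .
\]
In both cases $\Phi<0$ implies $b>0$ and $\beta>0$, so $\Phi$ is smooth there and $\nabla\Phi\ne0$.

For $\Phi_1$ we have $h=b^2-kb^\gamma$ and $\mu=k$. Put $t=a/b$ and $u=kb^{\gamma-2}$. If $\Phi_1<0$, then $t<1$, $u<1$ and $k|w|^2<b^2$. Substituting $\beta=b(1-\gamma u/2)$ and $h''=2+\gamma(1-\gamma)u$ gives
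\[
b^{-4}P=-3(1-t)^3(1+t)+\gamma u\big(t^3-6t+\tfrac92\big)+O(\gamma^2u).
\]
The second bracket equals $-\frac12$ at $t=1$, and away from $t=1$ the first term is bounded above by a negative constant. So $P\le-\gamma ub^4/5$ once $\gamma$ is fixed small enough. For $b\le1$ the other terms in \eqref{eq_M} are at most $Ckb^3=Cub^{5-\gamma}$. Thus \eqref{eq_M} is negative for $b\le b_0$, if $b_0$ is small.

For $\Phi_2$ we may assume $k=1$ by scaling. Then $h=b^2+2b$, $\beta=b+1$ and $\mu=\frac1{25}$. If $\Phi_2<0$, then $a<\beta$ and $\mu|w|^2\le2b\beta$. Expanding, and using $\beta-b=1$, one checks that
\[
-\beta P=3b(\beta^2-a^2)(\beta-a)^2+a^3(4\beta-3a).
\]
If $a\ge\beta/2$, then $-P\ge a^3\ge B/9$. If $a\le\beta/2$, then $-P\ge a^3+\frac9{16}b\beta^2\ge B/9$. The last term in \eqref{eq_M} is at most $4\mu\cdot2b\beta\cdot10\beta\le80\mu B$. Altogether \eqref{eq_M} is at most $(-\frac{64}9+\frac{144}{25})B<0$.
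\end{proof}
\end{appendix}

\end{document}
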